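# AREA AND DIMENSION OF JULIA SETS FOR CRITICAL CIRCLE MAPPINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real-analytic homeomorphism of the circle with at least one critical point and irrational rotation number. We prove that the set of points whose orbits stay in a thin complex neighborhood of the circle has zero area and Hausdorff dimension two. There is no restriction on the rotation number, nor on the number and orders of the critical points. In particular, the Julia set of the standard cubic Blaschke product and the limit sets of holomorphic commuting pairs have zero area and dimension two. The proof rests on the observation that odd powers preserve the hyperbolic area $dx\,dy/y^2$, and that the flux of this measure into the circle vanishes.

## Introduction

The rigidity theory of critical circle mappings was built in the complex plane. De Faria [dF] extended their return maps to *holomorphic commuting pairs*, and showed that the limit sets of such pairs carry no invariant line fields. This was a key step in his proof of the universality of scaling ratios. Yampolsky [Ya] obtained complex bounds for all irrational rotation numbers. De Faria and de Melo [dFM] derived $C^{1+\alpha}$ rigidity for bounded type from the fact that the critical point is a deep point of the limit set.

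The size of these limit sets has remained unknown. The basic example is the Julia set of the Blaschke product
$$B_t(z)=e^{2\pi it}z^2\,\frac{z-3}{1-3z},\tag{1}$$
with $t$ chosen so that the rotation number on the unit circle is irrational. Surgery on $B_t$ produces the quadratic polynomials with a Siegel disk of bounded type. Their Julia sets have zero area, by Petersen [P], and dimension less than two, by McMullen [McM$_3$]. Both proofs use the fact that the Julia set lies on one side of the invariant curve, which fails for $B_t$ itself. Lim [Li] proved the absence of invariant line fields for a class of rational maps with an invariant curve of bounded type, which contains the corresponding maps (1). He asked whether their Julia sets have zero area, and whether they have dimension less than two.

There are two precedents, and they point in different directions. Thurston [Th] and Sullivan [Su] showed that the limit sets of certain degenerate Kleinian groups have zero area and dimension two. In McMullen's dictionary [McM$_2$], such groups correspond to infinitely renormalizable maps. However, for periodic points of quadratic-like renormalization, Avila and Lyubich [AL$_1$] found three possibilities:

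- the *lean* case, with dimension less than two;
- the *balanced* case, with zero area and dimension two;
- the *black hole* case, with positive area.

The first and third cases both occur [AL$_1$], [AL$_2$], and the Feigenbaum polynomial is lean, by the computer-assisted work of Dudko and Sutherland [DS]. The balanced case requires an exact coincidence. As far as we know, no holomorphic example with periodic combinatorics was known. (On the real line, one can reach it by varying a real critical exponent [DG].)

We prove that for critical circle mappings the coincidence always takes place. Write $\mathbb T=\mathbb R/\mathbb Z$ and $A(h)=\{z\in\mathbb C/\mathbb Z:|\operatorname{Im}z|<h\}$. By a *critical circle mapping* we mean a real-analytic homeomorphism $f$ of $\mathbb T$ with irrational rotation number and at least one critical point. For small $h$ let
$$K(h)=\{z: f^k(z)\in A(h)\text{ for all }k\ge0\}.$$
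A *hyperbolic set* is a compact forward invariant set on which $f$ is expanding.

**Theorem A.** *Let $f$ be a critical circle mapping. For all sufficiently small $h>0$, the set $K(h)$ has zero area and contains hyperbolic sets of Hausdorff dimension arbitrarily close to two.*

The *hyperbolic dimension* of a Julia set is the supremum of the dimensions of its hyperbolic subsets.

**Theorem B.** *Let $f$ be a rational map that restricts to a critical circle mapping of the unit circle. Then its Julia set $J(f)$ has hyperbolic dimension two. Suppose in addition that each critical point is attracted to an attracting cycle, or lands on the unit circle, or lands on a repelling cycle. Then either $J(f)$ has zero area, or $J(f)$ is the sphere and $f$ is ergodic with respect to area.*

**Corollary.** *For every irrational rotation number, the Julia set of $B_t$ has zero area and Hausdorff dimension two.*

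Theorem B answers both of Lim's questions whenever the invariant curve is a round circle: the first affirmatively, the second negatively. Rational Julia sets of zero area and dimension two were first found by Shishikura [Sh], through a Baire category argument. The map (1) with golden mean rotation number is a specific example (compare Problem 5 in [Ly$_2$]).

The next result strengthens the line field statement in [dF, Theorem IV.2].

**Theorem C.** *The limit set of a holomorphic commuting pair with geometric boundaries and irrational rotation number has zero area and Hausdorff dimension two.*

The mechanism behind these results is seen most clearly in a family with an explicit invariant measure. Let $\mu=dx\,dy/y^2$, where $z=x+iy$.

**Theorem D.** *Let $f$ be a composition of elements of $PSL_2(\mathbb R)$ and of at least one odd power $z^d$, $d\ge3$. Suppose its rotation number on $\mathbb R\cup\{\infty\}$ is irrational. Then $f$ preserves $\mu$, and is ergodic and conservative on the Riemann sphere.*

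The maps $(z^3+a)/(1-az^3)$, $a\in\mathbb R$, provide examples with every irrational rotation number.

Informally, an orbit near the circle performs a random walk on the levels of renormalization, and the three cases above correspond to the sign of its drift. This point of view comes from [BKNS] and [AL$_1$]. The new observation is that $\mu$ is asymptotically invariant near the circle and has no net flux into it, so that the drift is zero. The flux is then used much as in Thurston's proof of the Ahlfors conjecture for tame ends [Th], where a volume preserving flow has to cross surfaces of bounded area. We need neither complex bounds nor convergence of renormalization. The method does not apply to even powers, or to invariant curves with different inner and outer criticalities, and that part of Lim's question remains open.

The paper is organized as follows. Section I recalls the real bounds. In section II we construct an expanding metric near the circle, and in section III we compute the flux. In section IV we surround the circle by collars which an orbit can leave only through a gate of bounded hyperbolic size. Theorem A is proved in sections V and VI, and the other theorems in section VII.

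## I. Notation and real bounds

Until the end of section VI, $f$ is a critical circle mapping and $\mathcal C\subset\mathbb T$ is its critical set. Near each $a\in\mathbb T$ we can write
$$f=f(a)+H^d,\tag{2}$$
where $d$ is odd, $H$ is conformal and real on the real axis, $H(a)=0$ and $H'(a)>0$. The point $a$ is critical exactly when $d\ge3$.

We write $z_k=f^k(z)$, and $x_k=f^k(x)$ for $x\in\mathbb T$. Euclidean disks are denoted by $D(z,r)$, and balls for the hyperbolic metric $|dz|/|y|$ by $B(z,R)$. The measure $\mu$ gives no mass to $\mathbb T$. Constants denoted by $C$, and those implicit in $\asymp$, depend only on $f$. Statements involving a level $n$ are meant for all sufficiently large $n$.

By Yoccoz's theorem [Yo], $f$ is conjugate to a rotation. Let $q_n$ be its closest return times. Let $I_n(x)$ be the short closed interval with endpoints $x$ and $f^{q_n}(x)$, and let $\ell_n(x)$ be its length. Then $f(I_n(x))=I_n(f(x))$. Any $q_{n+1}$ consecutive images of $I_n(x)$ have disjoint interiors, and any $2q_{n+1}$ consecutive images cover the circle.

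The following are the real bounds of Herman [H] and Świątek [Sw]. For proofs with several critical points, see [EF, §3] and [EFG, Theorem 2.2 and Lemma 4.1]. We denote the Schwarzian derivative by $S$.

**Theorem I.1.** *There exists $\lambda\in(0,1)$ such that the following hold for all $x\in\mathbb T$ and $c\in\mathcal C$.*

*(a) $\ell_n(f^{q_n}(x))\asymp\ell_n(x)$.*

*(b) $\ell_n(x)\le C\lambda^n$. Moreover $\ell_{n+1}(c)\asymp\ell_n(c)$, and $\ell_{n+k}(c)\le C\lambda^k\ell_n(c)$ for all $k\ge0$.*

*(c) At regular points, $Sf^j<0$ on $I_n(c)$ for $1\le j\le q_{n+1}$, and on $I_{n+1}(c)$ for $1\le j\le q_n$.* □

Let $T_n(x)=f^{-q_n}(I_n(x))\cup I_n(x)\cup f^{q_n}(I_n(x))$.

**Lemma I.2.** *There exists $\kappa\in(0,1)$ such that $T_n(x)$ contains the $\kappa\ell_n(x)$-neighborhood of $I_n(x)$ in $\mathbb T$, has length at most $\ell_n(x)/\kappa$, and $\kappa\le\ell_n(x')/\ell_n(x)\le1/\kappa$ for $x'\in T_n(x)$. For arbitrary $x,x'\in\mathbb T$,*
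$$\ell_n(x')\le C\max\{\ell_n(x),|x-x'|\}.\tag{3}$$

*Proof.* If $x'\in I_n(x)$, then $I_n(x')\subset T_n(x)$ and $I_n(x)\subset T_n(x')$. So the first assertions follow from Theorem I.1(a). For (3), either $x\in T_n(x')$, or $|x-x'|\ge\kappa\ell_n(x')$. □

## II. An expanding metric

Let $\|DF(z)\|=|F'(z)|\,|y|/|\operatorname{Im}F(z)|$ be the derivative of a map $F$ in the hyperbolic metric. If $F$ is conformal and real on the real axis, Taylor's formula gives
$$\log\|DF(z)\|=-\tfrac13SF(x)\,y^2+O(y^4)\tag{4}$$
near that axis. We first correct the sign of $Sf$ by a coboundary. For unimodal maps, a correction of this kind appears in [GSS].

**Lemma II.1.** *There exist a continuous function $\phi\ge0$ on $\mathbb T$ and $\varepsilon>0$ such that $Sf+(\phi\circ f)(f')^2-\phi\le-\varepsilon$ at every regular point.*

*Proof.* Put $s_0=0$ and $s_j=Sf^j+\varepsilon\sum_{i<j}(Df^i)^2$. These are continuous functions from $\mathbb T$ to $[-\infty,\infty)$, and $s_j=-\infty$ at the critical points of $f^j$. At the other points,
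$$s_{j+k}=s_j+(Df^j)^2\,s_k\circ f^j .$$
Fix $c\in\mathcal C$ and $n$ as in Theorem I.1(c), and let $J=I_n(c)\cup I_{n+1}(c)$. For small $\varepsilon$, we have $s_j\le0$ on $I_n(c)$ for $j\le q_{n+1}$, and on $I_{n+1}(c)$ for $j\le q_n$. Both $f^{q_{n+1}}(I_n(c))$ and $f^{q_n}(I_{n+1}(c))$ lie in $J$, so $s_j\le0$ on $J$ for all $j$.

Every point enters $J$ within $q_{n+1}$ steps. Hence $\phi=\sup_{j\ge0}s_j$ equals $\max_{j\le q_{n+1}}s_j$, which is finite and continuous. Finally, $s_1+(f')^2\phi\circ f=\sup_{j\ge1}s_j\le\phi$. □

Define the metric $\sigma=e^{-\phi(x)y^2/3}|dz|/|y|$ and the function $\alpha(z)=|y|/\operatorname{dist}(z,\mathcal C)$.

**Proposition II.2.** *There exist $h_0,\gamma>0$ such that $\log\|Df(z)\|_\sigma\ge\gamma\,\alpha(z)^2$ whenever $z\in A(h_0)$ and $f(z)\notin\mathbb T$.*

*Proof.* At a point with argument $t$, the hyperbolic derivative of $z^d$ is $d\,|\sin t|/|\sin dt|$. For $d\geq3$, its logarithm is at least a positive multiple of $\sin^2t$. Near a critical point $c$, (2) and (4) therefore give
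$$\log\|Df(z)\|_\sigma\ge\frac{y^2}{C|z-c|^2}-Cy^2 .$$
This proves the inequality on small disks about the critical points. Outside these disks, (4) gives
$$\log\|Df(z)\|_\sigma=-\tfrac13\big[Sf+(\phi\circ f)(f')^2-\phi\big](x)\,y^2+o(y^2)$$
uniformly as $y\to0$, and Lemma II.1 applies. □

We fix $h_0<1/4$ and put $A=A(h_0)$. We take $h_0$ so small that $f$ is holomorphic near $\overline A$, has no non-real critical points there, and $h_0^2\max\phi\le3\log2$. On $A$, the metric $\sigma$ then lies between one half of the hyperbolic metric and the hyperbolic metric. From now on, preimages are taken inside $A$.

**Lemma II.3.** *Suppose $z_0,\dots,z_k\in A(e^{-2R}h_0)\setminus\mathbb T$. Then the branch $g$ of $f^{-k}$ sending $z_k$ to $z_0$ extends univalently to $B(z_k,R)$. For $r\le R$ and $0\le j\le k$, we have $f^jg(B(z_k,r))\subset B(z_j,2r)$.*

*Proof.* Lift the radii of $B(z_k,R)$ one step at a time. As long as a lift stays in $A$, it avoids $\mathbb T$, the map $f$ is a local homeomorphism along it, and its $\sigma$-length does not exceed that of the radius. So its hyperbolic length is at most twice that of the radius. It therefore remains in a compact subset of $A\setminus\mathbb T$, and can be continued to the end. These lifts define $g$, which is injective because $f^k\circ g$ is the identity. □

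**Lemma II.4.** *Let $Y$ be a Borel set with $f(Y)\subset Y$, and let $z$ be a density point of $Y$. Suppose the orbit of $z$ lies in $A(e^{-4R}h_0)\setminus\mathbb T$, and $\limsup\alpha(z_k)>0$. Then $\mu(B(z_k,R)\setminus Y)\to0$.*

*Proof.* By Proposition II.2, $\|Df^k(z)\|\to\infty$. Let $g_k$ be the branch of $f^{-k}$ on $B(z_k,2R)$ with $g_k(z_k)=z$. By Koebe's theorem, $g_k$ has uniformly bounded distortion on $B(z_k,R)$, and the images of these balls have bounded shape and shrink to $z$. The conclusion follows because $g_k(B(z_k,R)\setminus Y)$ is disjoint from $Y$. □

**Lemma II.5.** *If $h\le e^{-5}h_0$, then the orbit of almost every point of $K(h)$ converges to $\mathbb T$.*

*Proof.* An orbit in $K(h)$ which does not converge to $\mathbb T$ eventually enters, for some rational $s<2h$, the set
$$\{z\in K(s):\limsup|\operatorname{Im}z_k|>s/2\}.$$
It suffices to show that this set contains no density point of $K(s)$. At such a point, Lemma II.4 would give $\mu(B(z_k,1)\setminus K(s))\to0$. But a definite part of $B(z_k,1)$ lies outside $A(s)$ whenever $|\operatorname{Im}z_k|>s/2$. □

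## III. Hyperbolic area and its flux

**Lemma III.1.** *For odd $d$, the map $Q(z)=z^d$ preserves $\mu$.*

*Proof.* In the coordinates $z=e^{u+it}$ we have $\mu=du\,dt/\sin^2t$, and $Q$ multiplies both coordinates by $d$. So the density of $Q_*\mu$ is
$$\frac1{d^2}\sum_{j=0}^{d-1}\frac1{\sin^2((t+2\pi j)/d)} .$$
Since $d$ is odd, $2j$ runs over all residues modulo $d$. The partial fraction expansion $\sin^{-2}t=\sum_{m\in\mathbb Z}(t+\pi m)^{-2}$ now shows that this density equals $\sin^{-2}t$. □

The failure of invariance for $f$ is recorded by
$$\omega=f_*(\mu|A)-\mu|A .$$
This is a locally finite, absolutely continuous signed measure on the complement of $\mathbb T$ in the cylinder.

**Proposition III.2.** *(a) The measure $|\omega|$ is finite, and $|\omega|(A(h))\le Ch^\beta$ for some $\beta>0$.*

*(b) The total mass of $\omega$ is zero.*

*Proof.* (a) The density of $\omega$ has compact support and is bounded outside any neighborhood of $\mathbb T$. Let $a\in\mathbb T$ and $v=f(a)$, and write $f$ near $a$ as in (2). The other preimages of $v$ in $\overline A$ are finite in number, non-real and regular. They contribute a bounded density near $v$. By (4),
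$$H_*\mu=\mu+b\,dx\,dy,\quad\text{with } b \text{ bounded}.\tag{5}$$
By Lemma III.1, the density of $\omega$ at a point $w$ near $v$ is therefore $O(|w-v|^{2/d-2})$. Covering $\mathbb T$ by finitely many such neighborhoods, we obtain (a) with $\beta=2/\max d$.

(b) For a holomorphic map $F$ which is real on the real axis, and a bounded function $\eta$ with compact support, put
$$N_\varepsilon(F,\eta)=\int_{|\operatorname{Im}F|>\varepsilon}\eta\,d\mu-\frac2\varepsilon\int\eta(x)F'(x)\,dx .$$
Since $\int_{\mathbb T}f'\,dx=1$, we have $\omega\{|y|>\varepsilon\}=N_\varepsilon(f,1_A)-N_\varepsilon(\mathrm{id},1_A)$. We must show that this tends to zero with $\varepsilon$.

First we claim that
$$N_\varepsilon(F,\eta)-N_\varepsilon(\mathrm{id},\eta)\to0\tag{6}$$
if $\eta$ is even in $y$ and smooth near the real axis, and $F'>0$ at the real points of its support. Fix a small $s>0$. Over $\{|y|\ge s\}$, the two integrals with respect to $\mu$ have the same finite limit. On the rest of the support, the condition $|\operatorname{Im}F|>\varepsilon$ reads $|y|>y_\varepsilon(x)$, where $y_\varepsilon=\varepsilon/F'+O(\varepsilon^3)$. Also $\eta(x+iy)=\eta(x)+O(y^2)$. So the two integrals differ by
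$$2\int\eta(x)\Big(\frac1{y_\varepsilon(x)}-\frac1\varepsilon\Big)dx+o(1)=\frac2\varepsilon\int\eta\,(F'-1)\,dx+o(1),$$
which proves the claim.

Let $\chi$ be a smooth non-increasing function on $[0,\infty)$, equal to $1$ near $0$ and with small support. For $c\in\mathcal C$ put $\eta_c=\chi(|H|)$, with $H$ as in (2). The claim applies to $F=f$ and $\eta=1_A-\sum_c\eta_c$. It also applies to $F=H$ and $\eta=\eta_c$. By linearity, it remains to show that $N_\varepsilon(H^d,\eta_c)-N_\varepsilon(H,\eta_c)\to0$.

We change variables by $\zeta=H(z)$. The bounded density in (5) makes the same contribution to both terms in the limit. So we have to compare
$$N_\varepsilon\big(Q,\chi(|\zeta|)\big)\quad\text{and}\quad N_\varepsilon\big(\mathrm{id},\chi(|\zeta|)\big).$$
By Lemma III.1, the first of these equals $N_\varepsilon(\mathrm{id},\chi(|\zeta|^{1/d}))$. Both $\chi(|\zeta|)$ and $\chi(|\zeta|^{1/d})$ are averages of indicator functions of disks $D(0,R)$, with $R$ in a compact subset of $(0,\infty)$. For such a disk,
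$$N_\varepsilon(\mathrm{id},1_{D(0,R)})=4\int_\varepsilon^R\frac{\sqrt{R^2-y^2}}{y^2}\,dy-\frac{4R}\varepsilon=-2\pi+O(\varepsilon/R).$$
Hence both quantities tend to $-2\pi$. □

For $U\subset A$, define the sets of entering and exiting points,
$$\operatorname{In}U=f^{-1}(U)\setminus U,\qquad\operatorname{Out}U=U\setminus f^{-1}(U).$$

**Corollary III.3.** *Suppose the Borel set $U\subset A$ either contains a neighborhood of $\mathbb T$ or is disjoint from one. Then $\operatorname{In}U$ and $\operatorname{Out}U$ have finite $\mu$-measure, and*
$$\mu(\operatorname{In}U)-\mu(\operatorname{Out}U)=\omega(U).\tag{7}$$

*Proof.* In the second case this is the definition of $\omega$. In the first case, let $U'$ be the complement of $U$ in the cylinder. Then
$$\omega(U')=\mu(A\setminus f^{-1}(U))-\mu(A\setminus U)=\mu(\operatorname{Out}U)-\mu(\operatorname{In}U),$$
and $\omega(U')=-\omega(U)$ by Proposition III.2(b). □

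## IV. Collars and gates

The *collars* of level $n$ are the neighborhoods of the circle given by
$$V_n(\delta)=\{x+iy:|y|<\delta\,\ell_n(x)\}.$$
The first lemma says that a point in a thin collar follows the real orbit below it for a full return. Estimates of this type are familiar from the proofs of complex bounds; compare [dFM].

**Lemma IV.1.** *There exist $L\ge2$ and $\delta_0\in(0,\kappa^2/L]$, and for each $\delta\in(0,\delta_0]$ some $\varepsilon(\delta)>0$, such that the following hold for $x\in\mathbb T$ and $0\le k\le2q_{n+1}$.*

*(a) The set $f^k(D(x,\delta\ell_n(x)))$ contains $D(x_k,\varepsilon(\delta)\ell_n(x_k))$, and is contained in $D(x_k,L\delta\ell_n(x_k))\cap V_n(L\delta)$.*

*(b) If $T_n(x_j)\cap\mathcal C=\emptyset$ for $0\le j<k$, then for $z\in D(x,\delta_0\ell_n(x))$,*
$$\frac{|\operatorname{Im}z_k|}{\ell_n(x_k)}\ge\frac1L\,\frac{|\operatorname{Im}z|}{\ell_n(x)} .$$

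*Proof.* Write $T^j=T_n(x_j)$, and call $j$ a *critical time* if $T^j$ meets $\mathcal C$. Each point lies in at most $12$ of the intervals $T^j$ with $j<2q_{n+1}$. So the number of critical times is bounded.

Suppose first that there is no critical time $j<k$. Let $\Delta$ be the open square with diagonal $T^k$. We show, by descending induction on $j$, that $f^{j-k}:T^k\to T^j$ extends to a univalent map $g_j:\Delta\to A$, symmetric about the real axis, whose image has diameter at most $25|T^j|$.

Assume this for $j+1$. Since $n$ is large, $g_{j+1}(\Delta)$ lies in a small disk centered on $\mathbb T$. The component of the preimage of that disk which contains $T^j$ is compactly contained in $A$, and is a branched covering of the disk. The domain $g_{j+1}(\Delta)$ is simply connected and meets $\mathbb T$ only in $T^{j+1}$, so it contains no critical value. Hence $g_j$ exists.

By Proposition II.2, $g_j$ does not increase $\sigma$-lengths. Let $t$ be an interior point of $T^k$, and let $r=\operatorname{dist}(t,\partial T^k)$. For $0<s_0<s<r$, the segment from $t+is_0$ to $t+is$ has $\sigma$-length at most $\log(s/s_0)$. On the other hand, our choice of $h_0$ shows that a path in $A$ from height $y_0$ to height $y_1$ has $\sigma$-length at least $\log(y_1/y_0)-\log2$. Letting $s_0\to0$, we get $\operatorname{Im}g_j(t+is)\le2s\,g_j'(t)$. Consequently
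$$|g_j'(t+is)|\le\frac{2\operatorname{Im}g_j(t+is)}s\le4g_j'(t).$$
Koebe's one-quarter theorem on $D(t,r/\sqrt2)$ gives $r\,g_j'(t)\le3|T^j|$. So every point of $g_j(\Delta)$ is within $12|T^j|$ of $T^j$, and the induction is complete.

Now $g_0$ maps $I_n(x_k)$ onto $I_n(x)$. By Lemma I.2 and Koebe's distortion theorem, $|g_0'|\asymp\ell_n(x)/\ell_n(x_k)$ on the $\frac12\kappa\ell_n(x_k)$-neighborhood of $I_n(x_k)$. This gives (b), and the two inclusions of disks in (a), in the absence of critical times.

Next, suppose $T^0$ contains a critical point of order $d$, and let $\ell=\ell_n(x)$. Then $\ell_n(x_1)\asymp\ell^d$, and $|f'|\le C\ell^{d-1}$ on $D(x,\ell)$. Moreover, $Q(D(a,s))\supset D(a^d,s^d)$ for all $a$ and $s$, because $|w-a^d|$ is the product of the distances from $a$ to the $d$-th roots of $w$. Thus both inclusions of disks hold for this single step.

In general, $f^k$ is a composition of a bounded number of maps of these two kinds. The inclusion in $V_n(L\delta)$ follows from Lemma I.2, after increasing $L$ and decreasing $\delta_0$. □

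**Lemma IV.2.** *Suppose an orbit in $A\setminus\mathbb T$ converges to $\mathbb T$. Then $\limsup\alpha(z_k)>0$.*

*Proof.* Suppose instead that $\alpha(z_k)\to0$. For large $n$ we have $z_0\notin V_n(\delta_0)$. Let $k=k(n)$ be the first time such that $z_{k+1}\in V_n(\delta_0)$. Then $k(n)\to\infty$ as $n\to\infty$.

Write $z_k=x+iy$, so that $\ell_n(x)\le|y|/\delta_0$. On $A$ we have $|f''/f'|\le C/\operatorname{dist}(\cdot,\mathcal C)$. Since $\alpha(z_k)\to0$, the ratio $f'/f'(x)$ tends to $1$ uniformly on $D(x,2|y|/\delta_0)$. Therefore
$$|\operatorname{Im}z_{k+1}|\ge\tfrac12f'(x)|y|,\quad|z_{k+1}-f(x)|\le2f'(x)|y|,\quad\ell_n(f(x))\le2f'(x)|y|/\delta_0 .$$
Put $x'=\operatorname{Re}z_{k+1}$. By (3), these inequalities give $|\operatorname{Im}z_{k+1}|\ge\ell_n(x')/C$.

Let $j<2q_{n+1}$ be the first time at which $T_n(x'_j)$ contains a critical point. By Lemma IV.1, the point $z_{k+1+j}$ has height at least $\ell_n(x_j')/C$, and is within $C\ell_n(x'_j)$ of that critical point. So $\alpha(z_{k+1+j})\ge1/C$ at arbitrarily large times, a contradiction. □

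For the rest of this section, fix a critical point $c$ of order $d$, and write $\ell_n=\ell_n(c)$. Let $\tau=H^{-1}(e^{2\pi i/d}H)$ be the local symmetry of $f$ at $c$, so that $f\circ\tau=f$. Put
$$a_n=f^{-q_n}(c),\qquad D_n=D(a_n,\delta\ell_n(a_n)).$$
Note that $|a_n-c|=\ell_n(a_n)\asymp\ell_n$. If $\delta<\frac14\sin(2\pi/d)$, then on $\tau(D_n)$ we have $|y|\asymp\ell_n$ and, by (3), $\ell_n(x)\le C\ell_n$. The constants here do not depend on $\delta$. We can therefore fix $\delta\le\delta_0/2$ so that
$$\tau(D_n)\cap V_n(L\delta)=\emptyset.\tag{8}$$

*Definition 1.* Let $V_n'=V_n(\delta)$ and $V_n=V_n(L\delta)$. The *gate* of level $n$ is
$$G_n=\{z\in V_n\setminus V_n':\operatorname{Re}z\in T_n(c)\}.$$
We denote by $Y_n$ the set of points whose entire forward orbit lies in $V_n$.

By Lemma I.2, $\mu(G_n)\asymp1$, and the two halves of $G_n$ lie within bounded hyperbolic distance of $c\pm i\ell_n$. The set $Y_n$ is Borel, forward invariant, and symmetric about $\mathbb T$.

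**Lemma IV.3.** *(a) If $z\in V_n'\setminus Y_n$, then the orbit of $z$ visits $G_n$ before leaving $V_n$.*

*(b) There is a Borel set $U_n$ with $V_n'\subset U_n\subset V_n$ and $\operatorname{Out}U_n\subset G_n$.*

*Proof.* Given $z=x+iy\in V_n'$, choose $1\le k\le2q_{n+1}$ with $x_k\in I_n(c)$. By Lemma IV.1(a), the points $z_0,\dots,z_k$ lie in $V_n$, and $|z_k-x_k|<\kappa^2\ell_n(x_k)\le\kappa\ell_n$. So $\operatorname{Re}z_k\in T_n(c)$, and hence $z_k\in V_n'\cup G_n$. Repeating this argument proves (a).

For (b), let $U_n$ be the set of $z$ such that, for some $k\ge0$, the points $z_0,\dots,z_k$ lie in $V_n$ and $z_k\in V_n'\cup G_n$. If $z\in U_n\setminus G_n$, we have just seen that $k$ can be chosen positive. Then $f(z)\in U_n$. □

The next lemma says that $Y_n$ cannot be large near $c$ unless many points enter it.

**Lemma IV.4.** *There exists $\varepsilon_0>0$ such that*
$$\operatorname{area}\big(Y_n\cap D(c,\varepsilon_0\ell_n)\big)\le C\ell_n^2\,\mu(\operatorname{In}Y_n).$$

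*Proof.* By Lemma IV.1(a), we have $f^k(D_n)\subset V_n$ for $0\le k\le q_n$, and $f^{q_n}(D_n)\supset D(c,\varepsilon_0\ell_n)$ for some $\varepsilon_0>0$. The same lemma on the disk of twice the radius, together with Cauchy's estimate, gives $|Df^{q_n}|\le C$ on $D_n$.

Let $Z=D_n\cap f^{-q_n}(Y_n)$. Then $Z\subset Y_n$, and
$$\operatorname{area}(Y_n\cap D(c,\varepsilon_0\ell_n))\le C\operatorname{area}(Z).$$
We have $f(\tau(Z))=f(Z)\subset Y_n$, while $\tau(Z)$ is disjoint from $Y_n$ by (8). Thus $\tau(Z)\subset\operatorname{In}Y_n$. Finally, $\mu(\tau(Z))\asymp\operatorname{area}(Z)/\ell_n^2$. □

## V. The area theorem

We first show that very little mass can enter an invariant set which almost fills a sequence of gates.

**Proposition V.1.** *Let $G_m$ be the gates at some critical point. Let $Y\subset A$ be a Borel set with $f(Y)\subset Y$ and $\liminf_m\mu(G_m\setminus Y)=0$. Then $\mu(\operatorname{In}Y)\le|\omega|(Y)$.*

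*Proof.* The set $W=Y\cup U_m$ contains a neighborhood of $\mathbb T$. Since $Y$ is forward invariant, Lemma IV.3(b) gives $\operatorname{Out}W\subset G_m\setminus Y$. Also $\operatorname{In}W\supset(\operatorname{In}Y)\setminus V_m$. By (7),
$$\mu\big((\operatorname{In}Y)\setminus V_m\big)\le\mu(G_m\setminus Y)+|\omega|(Y)+|\omega|(V_m).$$
The collars $V_m$ shrink to $\mathbb T$, so the result follows on letting $m\to\infty$ along a subsequence. □

**Theorem V.2.** *The set of points whose orbits stay in $A$ and converge to $\mathbb T$ has zero area. Consequently, $K(h)$ has zero area for $h\le e^{-5}h_0$.*

*Proof.* The second assertion follows from the first and Lemma II.5. Suppose the first is false.

The points that land on $\mathbb T$ form a null set. So by Lemma IV.2 there is a critical point $c$ for which the following set $X$ has positive area. It consists of the points whose orbits stay in $A\setminus\mathbb T$, converge to $\mathbb T$, and satisfy
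$$\limsup_k\frac{|\operatorname{Im}z_k|}{|z_k-c|}>0.\tag{9}$$
We use the notation of Definition 1 for this critical point.

*Step 1. For every large $n$,*
$$\liminf_m\mu(G_m\setminus Y_n)=0.\tag{10}$$
Every orbit in $X$ eventually enters $Y_n$, and preimages of null sets are null. So $X\cap Y_n$ has positive area. Choose a point $z$ in it which is a density point of $Y_n$. All iterates of $z$ are also density points of $Y_n$.

By (9) and Theorem I.1(b), there is $R>0$ with the following property. For infinitely many $k$, the ball $B(z_k,R)$ contains one half of a gate $G_{m(k)}$, where $m(k)\to\infty$. After replacing $z$ by an iterate, we may assume that its orbit lies in $A(e^{-4R}h_0)$. Now (10) follows from Lemma II.4 and the symmetry of $Y_n$.

*Step 2. The set $Y_n$ is thin in the gates just below level $n$.* By Step 1, Proposition V.1 and Proposition III.2(a),
$$\mu(\operatorname{In}Y_n)\le|\omega|(V_n)\le C\lambda^{\beta n}.$$
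Let $\widehat G_m$ be the hyperbolic $1$-neighborhood of $G_m$. It lies in $D(c,C\ell_m)$. By Theorem I.1(b), we can fix $p$ such that
$$\widehat G_m\subset D(c,\varepsilon_0\ell_n)\cap V_n'\quad\text{whenever }m\ge n+p.\tag{11}$$
If also $m\le n+2p$, then $|y|\asymp\ell_n$ on $\widehat G_m$. Lemma IV.4 therefore gives
$$\mu(Y_n\cap\widehat G_m)\le C\lambda^{\beta n}\quad\text{for }n+p\le m\le n+2p.\tag{12}$$

*Step 3. The set $Y_n$ is thin in all deeper gates.* Let $m\ge n+p$. Put $n_j=n+jp$, and let $s$ be the largest index with $n_s+p\le m$. Then
$$G_m\cap Y_n\subset(G_m\cap Y_{n_s})\cup\bigcup_{j<s}Z_j,\qquad Z_j=G_m\cap(Y_{n_j}\setminus Y_{n_{j+1}}).$$
By (12), the first set on the right has $\mu$-measure at most $C\lambda^{\beta n_s}$.

Let $z\in Z_j$. By (11), $z\in V'_{n_{j+1}}$. So by Lemma IV.3(a), its orbit reaches a point $z_k\in G_{n_{j+1}}$ while staying in $V_{n_{j+1}}$. Let $g$ be the corresponding inverse branch on $B(z_k,2)$, given by Lemma II.3. By (12), the relative area of $Y_{n_j}$ in $B(z_k,1)$ is at most $C\lambda^{\beta n_j}$. Since $Y_{n_j}$ is forward invariant, Koebe's theorem gives the same bound for its relative area in $g(B(z_k,1))$. It also holds in the largest disk centered at $z$ that is contained in this set, and that disk lies in $B(z,2)$.

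By the Besicovitch covering theorem, $Z_j$ is covered with bounded multiplicity by such disks. They all lie in $D(c,C\ell_m)$, and $Z_j\subset Y_{n_j}$. Hence $\operatorname{area}(Z_j)\le C\lambda^{\beta n_j}\ell_m^2$, which means that $\mu(Z_j)\le C\lambda^{\beta n_j}$. Summing over $j$, we obtain
$$\mu(G_m\cap Y_n)\le C\lambda^{\beta n}\quad\text{for all }m\ge n+p .$$
Since $\mu(G_m)\asymp1$, this contradicts (10) when $n$ is large. □

## VI. The dimension theorem

We now use the flux formula a second time. Since no mass is absorbed by the circle, no mass can come out of it either. This forces most points near a critical point to return many times before they escape.

Fix $h\le e^{-5}h_0$ and let $\Omega=A(e^{-10}h)$. Let $\Omega_k$ be the set of $z$ with $z_0,\dots,z_k\in\Omega$. These are decreasing neighborhoods of $\mathbb T$, and their intersection has zero area by Theorem V.2. The measure
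$$\nu=f_*\big(\mu|(A\setminus\Omega)\big)+|\omega|$$
is finite and absolutely continuous, so $\nu(\Omega_k)\to0$.

**Lemma VI.1.** *If $Z\subset\Omega$ is a Borel set with $\Omega\cap f^{-1}(Z)\subset Z$, then $\mu(\operatorname{Out}Z)\le\nu(Z)$.*

*Proof.* We have $\operatorname{In}\Omega_k=f^{-1}(\Omega_k)\setminus\Omega$. So (7) gives $\mu(\operatorname{Out}\Omega_k)\le\nu(\Omega_k)$.

The set $U=Z\setminus\Omega_k$ is disjoint from a neighborhood of $\mathbb T$. A point of $\operatorname{In}U$ either lies outside $\Omega$, or lies in $Z$ and hence in $\operatorname{Out}\Omega_k$. Moreover, $\operatorname{Out}U\supset(\operatorname{Out}Z)\setminus\Omega_k$. Applying (7) to $U$, we get
$$\mu\big((\operatorname{Out}Z)\setminus\Omega_k\big)\le\mu\big(f^{-1}(Z)\setminus\Omega\big)+\mu(\operatorname{Out}\Omega_k)+|\omega|(Z)\le\nu(Z)+\nu(\Omega_k).$$
Now let $k\to\infty$. □

**Theorem VI.2.** *Let $O$ be a neighborhood of a critical point $c$. Then $K(h)$ contains hyperbolic sets whose intersections with $O$ have Hausdorff dimension arbitrarily close to two.*

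*Proof.* Fix a large integer $N$. For small $t>0$, let $B=B(c+it,1)$, and let $B'$ be the closed concentric ball of radius $2$. The constants below are independent of $N$ and $t$.

Let $v(z)$ be the number of visits of the orbit of $z$ to $B$ before it leaves $\Omega$, counting time zero. The sets $Z_j=\{z\in\Omega:v(z)\ge j\}$, $j\ge1$, satisfy the hypothesis of Lemma VI.1, and
$$\operatorname{Out}Z_j=\{z\in B:v(z)=j\}.$$
Therefore $\mu\{z\in B:v(z)\le N\}\le N\nu(Z_1)$. For any given $k$ we have $B\subset\Omega_k$ when $t$ is small, and then $Z_1\subset\Omega_k$ as well. So $\nu(Z_1)\to0$ as $t\to0$. Choose $t$ so small that $B'\subset O\cap\Omega$ and the set
$$W=\{z\in B:v(z)>N\}$$
has $\mu(W)\ge\mu(B)/2$. Then $\operatorname{area}(W)\ge t^2/C$.

On $B$, the function $\alpha$ is bounded below by an absolute constant. By Proposition II.2, each visit to $B$ therefore expands $\sigma$ by a definite factor $\Lambda>1$. For $z\in W$, let $k(z)$ be the time of the $N$-th return to $B$. Then
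$$r_z:=|Df^{k(z)}(z)|^{-1}\le C\Lambda^{-N}.$$
By Lemma II.3, the corresponding inverse branch $g_z$ is univalent on $B(z_{k(z)},5)\supset B(c+it,4)$, and its intermediate images lie in $A(h)\setminus\mathbb T$. By Koebe's theorem,
$$|g_z(w)-g_z(w')|\asymp r_z|w-w'|\quad\text{for }w,w'\in B'.\tag{13}$$
In particular, $g_z(B')\subset D(z,Cr_zt)$. This disk lies in $B'$ if $N$ is large.

These disks cover $W$. By the Vitali covering lemma, we can select finitely many disjoint ones, with branches $g_i$, times $k_i$ and ratios $r_i$, such that $\sum r_i^2\ge1/C$. The $g_i$ are contractions of $B'$ with disjoint images. Let $\Sigma$ be their limit set.

By (13) and [F, Proposition 9.7], there is a constant $b>0$ such that $\dim_H\Sigma\ge s$ whenever $\sum(br_i)^s\ge1$. For $0<s<2$ we have
$$\sum(br_i)^s\ge b^s\,(C\Lambda^{-N})^{s-2}\sum r_i^2\ge\frac{\Lambda^{N(2-s)}}{C'},$$
with $C'$ independent of $s$ and $N$. Hence $\dim_H\Sigma\ge2-C/N$.

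Finally, the union of the sets $f^j(g_i(\Sigma))$, $0\le j<k_i$, is compact and forward invariant, contains $\Sigma$, and lies in $A(h)\setminus\mathbb T$. By Proposition II.2, it is a hyperbolic set. □

Theorems V.2 and VI.2 together prove Theorem A.

## VII. Rational maps and holomorphic commuting pairs

We shall use the following dichotomy, due to Lyubich [Ly$_1$]; see [McM$_1$, Theorem 3.9]. Let $f$ be a rational map of degree at least two, with postcritical set $P$. Either $J(f)$ is the sphere and $f$ is ergodic, or $\operatorname{dist}(f^k(z),P)\to0$ for almost every $z\in J(f)$.

*Proof of Theorem B.* Hyperbolic sets lie in $J(f)$, so the first assertion follows from Theorem A.

Under the additional hypothesis, $P\cap J(f)$ is contained in the union of the unit circle and a finite set. Each point of this finite set lands on the circle or on a repelling cycle. An orbit in $J(f)$ which converges to $P$ therefore converges to the circle or to one of these cycles. The orbits of the first kind form a null set, by Theorem V.2. Those of the second kind land on the cycle, so there are only countably many. The dichotomy finishes the proof. □

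The critical points of $B_t$ are the point $1$ and the superattracting fixed points $0$ and $\infty$. So the Corollary follows.

*Proof of Theorem C.* Let $E_\theta(z)=z+\theta-\frac1{2\pi}\sin2\pi z$. By [dF, Theorems III.1 and IV.1, and the proof of Theorem IV.2], the given pair is quasiconformally conjugate to one of the pairs constructed there from $E_\theta$, for a $\theta$ with irrational rotation number. Quasiconformal maps preserve null sets, and they preserve the property of having dimension two [GV]. So it suffices to treat this model pair $\Gamma=(\xi,\eta,\nu)$.

The branches of $\Gamma$ are positive iterates of $E_\theta$ composed with integer translations. They define a piecewise holomorphic map $F$ on a bounded domain. The limit set $\mathcal K$ is the closure of the set of points that never leave this domain. Hence $\mathcal K$ is contained, for some $M$, in the closed set
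$$\{z:|\operatorname{Im}E_\theta^k(z)|\le M\text{ for all }k\ge0\}.$$

Each component of the preimage of the upper or lower half-plane under $E_\theta$ is a proper subdomain of a half-plane, and is mapped univalently onto its image half-plane [dF, §IV]. So inverse branches extend to all hyperbolic balls. By the Schwarz lemma and periodicity, $\|DE_\theta\|\ge1$ everywhere, and $\|DE_\theta\|$ is bounded away from $1$ on each strip $0<s\le|y|\le s'$. The proofs of Lemmas II.4 and II.5 therefore apply in strips of any height. They show that almost every orbit with bounded imaginary part converges to the real axis. By Theorem V.2, $\mathcal K$ has zero area.

For the dimension, recall that the domain of $F$ contains a neighborhood of $I=[\eta(0),\xi(0)]$. On the line, $F$ equals $\xi$ to the left of $0$ and $\eta$ to the right of $0$, with $\xi(x)>x$ and $\eta(x)<x$, and the third branch is used only near $0$, which it maps into $I$. Thus each branch maps the relevant part of a slightly larger open interval $I'\supset I$ compactly into $I'$. For small $s$, the rectangle $O=I'\times(-s,s)$ then lies in the domain of $F$, and $\operatorname{Re}F(z)\in I'$ for $z\in O$. It follows that every point of $O$ whose $E_\theta$-orbit stays in the strip $|y|<s$ belongs to $\mathcal K$. Theorem VI.2 now gives $\dim_H\mathcal K=2$. □

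*Proof of Theorem D.* Real Möbius maps preserve $\mu$, and so do odd powers, by Lemma III.1. Hence $f$ preserves $\mu$.

All critical values of $f$ lie on the circle $\mathbb R\cup\{\infty\}$, on which $f$ is minimal. So $f$ has no attracting or parabolic cycles. The boundary of a rotation domain lies in the postcritical set, so such a domain would contain a half-plane. This is impossible, since $f$ is not injective on a half-plane near a real critical point. By the classification of Fatou components [Mi], $J(f)$ is the sphere. Theorem B now shows that $f$ is ergodic.

By Theorem A, almost every orbit visits the complement of a fixed neighborhood of the circle infinitely often. This complement has finite $\mu$-measure. By Maharam's recurrence theorem [Aa, Theorem 1.1.7], $f$ is conservative. □

*Remark.* In Theorem D the invariant measure is infinite, so almost every orbit spends an asymptotically full proportion of its time in any given neighborhood of the circle. Thus almost every orbit is dense in the sphere, and yet is distributed according to the unique invariant probability measure of the circle mapping.
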